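# The non-archimedean big Picard theorem for Shimura varieties, period images and moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Borel's extension and algebraicity theorems for all Shimura varieties and all geometric period images, over every complete non-archimedean field of characteristic zero. There is no restriction on the prime, the reduction type or the value group. Over discretely valued $p$-adic fields we also prove the big Picard theorem and algebraicity for moduli of polarized manifolds with semiample canonical bundle.

## 1. Introduction

Let $K$ be a field of characteristic zero, complete for a nontrivial non-archimedean absolute value. Let $\mathbf D$ be the closed unit disc over $K$, and $\mathbf D^\times=\mathbf D\setminus\{0\}$.

Borel [Bo] proved that a holomorphic map from a punctured polydisc to a Shimura variety of torsion-free level extends to the Baily–Borel compactification. The best non-archimedean analogues known to us are the following.

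- Oswal, Shankar and Zhu [OSZ] prove extension and algebraicity for Shimura varieties *of abelian type* over *discretely valued* $p$-adic fields.
- Bakker, Oswal, Shankar and Yao [BOSY] treat all Shimura varieties over *discretely valued* fields, for *sufficiently large $p$*. They treat geometric period images under these two restrictions and a *good reduction* hypothesis, which they expect to be unnecessary.
- For algebraically closed $K$, Javanpeykar and Vezzani [JV] prove that $\mathcal A_g$ with level structure is Brody hyperbolic in residue characteristic $0$. They leave mixed characteristic open.
- Sun [Su], using Cherry and Ru [CR], proves algebraicity of analytic maps to $\mathcal M_g$ with level structure, over any algebraically closed $K$. He asks whether the same holds for $\mathcal A_g$, and suggests it for more general moduli of polarized varieties.

**Theorem A.** *Let $K$ be arbitrary, and let $X$ be one of the following:*

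*(a) the base change to $K$ of a Shimura variety of torsion-free level;*

*(b) the base change to $K$ of a geometric period image of torsion-free level;*

*(c) a quasi-projective $K$-variety carrying a smooth projective family whose period map is quasi-finite.*

*Then:*

*(i) Every analytic map $\mathbf D^\times\to X^{\rm an}$ extends to $\mathbf D\to\overline X^{\rm an}$, for any projective compactification $\overline X$.*

*(ii) Every analytic map $W^{\rm an}\to X^{\rm an}$, with $W$ a reduced $K$-scheme of finite type, is algebraic.*

*(iii) In cases (a) and (b), every analytic map $(\mathbf D^\times)^a\times\mathbf D^b\to X^{\rm an}$ extends to $\mathbf D^{a+b}\to (X^{\rm BB})^{\rm an}$.*

In (a), torsion-free refers to the images of the arithmetic groups in the adjoint group. Case (b) is meant in the sense of [BOSY, §2.2] and is recalled in §6. The condition in (c) is tested by embedding a finitely generated field of definition in $\mathbb C$.

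**Theorem B.** *Let $K$ be discretely valued of mixed characteristic. Let $X$ be a quasi-projective $K$-variety carrying a smooth projective family of polarized varieties with semiample canonical bundle, with quasi-finite moduli map. Then (i) and (ii) hold for $X$.*

Theorem A removes all the restrictions listed above and answers Sun's question. It also settles the case left open in [JV]: by (ii), an analytic map from a connected algebraic group is algebraic, hence constant by the complex theory. Theorem B needs no Torelli hypothesis. It is the $p$-adic counterpart of [VZ, DLSZ]. We do not prove Theorem B over $\mathbb C_p$.

**Method.** We start from the comparison of Yang and Zuo [YZ]: modulo $t$, Scholze's Riemann–Hilbert correspondence is Faltings' Simpson correspondence for the graded Higgs bundle. Their comparison is computed with the canonical lift $k\to B_{\rm dR}^+$, which is not integral but has bounded denominators. We use this idea to transport the norm of a $\mathbb Z_p$-local system to its Hodge bundles, where it plays the role of the Hodge metric.

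Over a discretely valued field, the bounded denominators show that kernels of Higgs fields are seminegative along transcendental curves (§7). This gives Theorem B. Over $\mathbb C_p$ there is no such lift. Instead we deform Faltings' local correspondence over $B_{\rm dR}^+$ and prove that the Hodge–Tate filtration cannot have an essential singularity (§4). This gives Theorem A.

## 2. Maps from punctured discs

Let $z$ be the coordinate on $\mathbf D$ and $\partial=z\,d/dz$. Let $\eta_r$ be the Gauss point of radius $r$, with norm $|\cdot|_r$. Every meromorphic function satisfies $|\partial g|_r\le |g|_r$. The symbol $\ll$ denotes inequality up to a constant factor.

A vector bundle on a projective variety has *model norms* $\|\cdot\|$: cover the variety by finitely many affinoids with frames, and take maximum norms. Model norms are unique up to bounded factors, and global sections are bounded.

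**Lemma 2.1.** *Line bundles on $\mathbf D^\times$ are trivial. If $K$ is algebraically closed, so are line bundles on $(\mathbf D^\times)^a\times \mathbf D^b$.*

*Proof.* Fix $0<|\varpi|<1$. Let $P_i$ be the closed polyannulus where the first $a$ coordinates have absolute value at least $|\varpi|^i$. Line bundles on $P_i$ are trivial: in dimension one $\mathcal O(P_i)$ is a principal ideal domain, and the general case is [vdP, Theorem 3.25].

Choose generators $e_i$ on $P_i$. The unit $e_{i+1}/e_i$ has the form $cz^m(1+h)$ with $\sup_{P_i}|h|<1$. Write $h=h^++h^-$, where $h^+$ collects the monomials with no negative exponent. Since $cz^m(1+h^+)$ is a unit on the whole space, we may divide $e_{i+1}$ by it, inductively in $i$. Then $|e_{i+1}/e_i-1|=|h^-|\le|\varpi|^{i-j}$ on $P_j$. So the $e_i$ converge to a generator. ∎

Thus a map $f:\mathbf D^\times\to X^{\rm an}\subset(\mathbb P^N)^{\rm an}$ is given by Laurent series $g_0,\dots,g_N$ without common zero. We call $f$ *meromorphic* if the following equivalent conditions hold:

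1. $f$ extends to $\mathbf D\to(\mathbb P^N)^{\rm an}$.
2. The rational functions on the Zariski closure of the image pull back to functions meromorphic at $0$.
3. Every $g_i$ has finite principal part.

For (2)⇒(3), note that each nonzero $g_i$ then has finitely many zeros, and use its Newton polygon. By (2), the notion does not depend on the embedding. By (3), it can be tested after enlarging $K$ and after a substitution $z\mapsto cz^m$.

In proving that $f$ is meromorphic we may make two reductions.

- **(R1)** Replace $X$ by a resolution of the Zariski closure of the image. The map lifts, because a nonzero coherent ideal on $\mathbf D^\times$ is invertible.
- **(R2)** If $K$ is algebraically closed, replace $X$ by a finite étale cover. Indeed, a finite étale cover of $\mathbf D^\times$ extends to a finite normal cover of $\mathbf D$ ([Lü]; [Ha, Theorem 1.6]). It therefore splits after some substitution $z\mapsto cz^m$.

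**Lemma 2.2.** *Let $Z$ be an integral projective variety over a subfield of $K$, with a big line bundle $\Lambda$. Let $f:\mathbf D^\times\to Z_K^{\rm an}$ have Zariski dense image in $Z$. Suppose a generator $e$ of $f^*\Lambda$ satisfies $\|e\|_r\gg r^N$ for some $N$, along a sequence $r\to0$. Then $f$ is meromorphic.*

*Proof.* For $s\in H^0(Z,\Lambda^m)$ write $f^*s=ge^m$. Then $|g|_r\ll r^{-mN}$ along the sequence, so $g$ has finite principal part. Ratios of such sections generate the function field of $Z$. ∎

## 3. The Hodge–Tate norm

Let $k$ be a *$p$-adic field*: complete, discretely valued, of mixed characteristic, with perfect residue field. Let $Y/k$ be smooth and projective, $\Delta$ a simple normal crossing divisor, and $U=Y\setminus\Delta$. Let $L$ be a torsion-free de Rham $\mathbb Z_p$-local system on $U$. We fix Fontaine's $t=\log[\varepsilon]$ and use it to trivialize Tate twists over $\widehat{\bar k}$.

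We use the following results.

**(H1)** [DLLZ, Theorems 3.2.7 and 3.2.12; see also RC, §2.2]. The filtered log connection $V=D_{\rm dR,log}(L)$ on $Y$ is the unique extension of $D_{\rm dR}(L)$ with residue eigenvalues in $\mathbb Q\cap[0,1)$. The sheaves $E^j=\mathrm{gr}^jV$ are vector bundles. We write $E=\bigoplus E^j$ and $\theta=\mathrm{gr}\nabla$. On the pro-Kummer étale site there is a horizontal filtered map
$$V\otimes\mathcal O\mathbb B_{\rm dR,log}\to L\otimes\mathcal O\mathbb B_{\rm dR,log}.$$
It is a filtered isomorphism over $U$. If the local monodromy along $\Delta$ is unipotent, it is a filtered isomorphism over $Y$ and the residues are nilpotent.

After a Tate twist, assume that $E^j=0$ unless $0\le j\le q$.

**(H2)** [Sch, Theorems 7.2 and 7.6, Proposition 7.9]. On $U_{\text{proét}}$ put $M=L\otimes\mathbb B_{\rm dR}^+$ and $M_0=(V\otimes\mathcal O\mathbb B^+_{\rm dR})^{\nabla=0}$. Then $t^qM\subset M_0\subset M$. The *Hodge–Tate filtration* $H_j$ is the image of $M\cap t^{-j}M_0$ in $M/tM=L\otimes\widehat{\mathcal O}$. We have
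$$M_0/tM_0\cong V\otimes\widehat{\mathcal O},\qquad H_j/H_{j-1}\cong E^j\otimes\widehat{\mathcal O}.\tag{3.1}$$

**(H3)** The $p$-adic cohomology of a smooth projective family is de Rham, and its $D_{\rm dR}$ is the filtered Gauss–Manin connection [Sch, Theorem 8.8]. A local system on a smooth connected variety is de Rham if it is so at one closed point, and $D_{\rm dR}$ commutes with pullback [LZ, Theorem 3.9].

Cover $Y^{\rm an}$ by finitely many affinoids on which the $E^j$ are free and which have toric charts $(x_1,\dots,x_d)$. We take the $x_i$ to be rational functions on $Y$, with $\Delta$ given on the affinoid by $x_1\cdots x_d=0$. Pass to the pro-finite Kummer étale cover that adjoins $\bar k$ and all roots of the $x_i$ and trivializes $L$. On this cover, by [DLLZ, §2.3],
$$\mathcal O\mathbb C_{\log}:=\mathrm{gr}^0\mathcal O\mathbb B_{\rm dR,log}=\widehat{\mathcal O}[y_1,\dots,y_d],\qquad y_i=t^{-1}\log([x_i^\flat]/x_i).$$
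So $\mathrm{gr}^0$ of the map in (H1) is a matrix of polynomials
$$\Pi(y_1,\dots,y_d):\ E\otimes\mathcal O\mathbb C_{\log}\to L\otimes\mathcal O\mathbb C_{\log}.\tag{3.2}$$
Its coefficients are bounded functions, because the cover is quasi-compact.

Let $u$ be a point of $U$ with values in a complete algebraically closed field $\Omega$. The lattice $L_u\otimes\mathcal O_\Omega$ defines a norm on $L_u\otimes\Omega$. By (3.1), this induces a subquotient norm on $E^j_u$, which we call the *Hodge–Tate norm*.

**Lemma 3.1.** *If the local monodromy is unipotent, the Hodge–Tate norm on $E^j$ is equivalent to a model norm, uniformly on $U$.*

*Proof.* We have $M\cap t^{-j}M_0\subset V\otimes\mathrm{Fil}^{-j}\mathcal O\mathbb B_{\rm dR}$. Hence, over $U$, the map $\Pi^{-1}$ carries $H_j$ into $\bigoplus_{i\le j}E^i\otimes\mathcal O\mathbb C$, and it induces (3.1) on graded pieces. Thus $\Pi(0)$ is a splitting of the Hodge–Tate filtration compatible with (3.1). By (H1), it is invertible on the whole cover, including the boundary. So $\Pi(0)$ and its inverse are bounded. ∎

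## 4. Regularity of the Hodge–Tate filtration

Let $C$ be any complete algebraically closed extension of $\mathbb Q_p$. Let $L$ be a $\mathbb Z_p$-local system on $\mathbf D_C^\times$, free of rank $\ell$, and put $M=L\otimes\mathbb B_{\rm dR}^+$.

A *flat lattice* is a submodule $t^qM\subset M_0\subset M$ together with isomorphisms (3.1), for some analytic vector bundles $V,E^j$ on $\mathbf D^\times_C$. The $E^j$ then have Hodge–Tate norms.

Since the $H_j/H_{j-1}$ are locally free, $M_0$ is locally a direct sum of modules $t^j\mathbb B_{\rm dR}^+$ in a suitable basis of $M$. So these structures are compatible with pullback. In particular, any map $\mathbf D_C^\times\to U^{\rm an}$ pulls (H2) back to a flat lattice.

**Theorem 4.1.** *Suppose $L$ has a flat lattice. After a substitution $z\mapsto cz^m$, each $E^j$ has a frame on $\mathbf D^\times$ in which the Hodge–Tate norm is uniformly equivalent to the maximum norm.*

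**Notation.** Let $S\subset \mathbf D$ be a closed disc or annulus centred at $0$, with radii in $|p|^{\mathbb Z}$. Let $S_\infty$ be the affinoid perfectoid obtained by adjoining all $z^{1/p^n}$. Let $\gamma$ be its automorphism $z^{1/p^n}\mapsto\zeta_{p^n}z^{1/p^n}$. Then
$$\widehat{\mathcal O}(S_\infty)=\mathcal O(S)\oplus\mathcal O(S)_\perp,$$
where the second summand is topologically spanned by the monomials with nonintegral exponent. On it, $\gamma-1$ has an inverse of norm at most $|p|^{-1}$.

Let $B_n=B^+_{\rm dR}(C)/t^n$, a $\mathbb Q_p$-Banach algebra, and let $\tilde z=[z^\flat]$. Let
$$A_n(S)\subset(\mathbb B_{\rm dR}^+/t^n)(S_\infty)$$
be the ring of series $\sum b_i\tilde z^i$, with $b_i\in B_n$, that satisfy the convergence conditions defining $\mathcal O(S)$. It is flat over $B_n$, and $A_1(S)=\mathcal O(S)$. Put $A(S)=\varprojlim A_n(S)$, and write $\partial$ also for $\tilde z\,d/d\tilde z$. Since $\gamma\tilde z=[\varepsilon]\tilde z$, the automorphism $\gamma$ is unipotent on $A_n(S)$, and $\log\gamma=t\partial$.

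**Lemma 4.2.** *Let $S$ be an annulus, and let $Q$ be a finite $B_n$-module with a nilpotent endomorphism $\nu$. If a submodule $N\subset Q\otimes_{B_n}A_n(S)$ is stable under $\nu+\partial$, then it is generated by $N\cap Q$.*

*Proof.* Dividing by $N\cap Q$, assume $N\cap Q=0$. Suppose $N\ne0$. Then its $t$-torsion $N[t]$ is a nonzero submodule of $Q[t]\otimes_C\mathcal O(S)$.

Choose a full $\nu$-stable flag $Q_i$ in $Q[t]$, and take $i$ minimal with $N'=N[t]\cap(Q_i\otimes\mathcal O(S))\neq0$. Then $N'$ embeds in $(Q_i/Q_{i-1})\otimes\mathcal O(S)\cong\mathcal O(S)$ as a nonzero $\partial$-stable ideal. Such an ideal is the unit ideal.

The element $v\in N'$ mapping to $1$ satisfies $\partial v=-\nu v$. So a power of $\partial$ kills $v$, and its Laurent expansion is constant. Thus $0\ne v\in N\cap Q$, a contradiction. ∎

*Proof of Theorem 4.1.*

**Step 1: extending $L$.** After a substitution, $L/p^4$ is trivial. The covers trivializing the $L/p^i$ then have $p$-groups as Galois groups. They extend to finite normal covers of $\mathbf D$, as in (R2). By Abhyankar's lemma, each becomes étale after adjoining a $p$-power root of $z$ and normalizing.

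Hence $L$ extends to a $\gamma$-equivariant local system on $\mathbf D_\infty$, equivariantly trivial modulo $p^4$. On the stalk at the origin, $\gamma$ acts by some $g_0\in\mathrm{GL}_\ell(\mathbb Z_p)$.

**Step 2: decompletion.** *On $\mathbf D_\infty$, the module $L\otimes\mathbb B^+_{\rm dR}$ has a basis $e$ with $\gamma e=eg$, where $g\in\mathrm{GL}_\ell(A(\mathbf D))$ and $\bar g=g\bmod t$ satisfies $|\bar g-1|\le|p|^3$.*

Modulo $t$ this is Faltings' argument [Fa]. The sheaf $L\otimes\widehat{\mathcal O}^+$ is free modulo $p$, so its $H^1$ on $\mathbf D_\infty$ is almost zero [Sch, Lemma 4.10]. Therefore $p$ times the standard basis modulo $p^4$ lifts to global sections. Dividing by $p$ gives a basis whose matrix $\bar g$ satisfies $|\bar g-1|\le|p|^3$.

Suppose the $\perp$-component of $\bar g$ has norm at most $|p|^m$, with $m\ge3$. Solve $(\gamma-1)h=-\bar g_\perp$ with $|h|\le|p|^{m-1}$, and replace $e$ by $e(1+h)$. The new matrix is congruent to $\bar g-\bar g_\perp$ modulo $p^{m+1}$. Iterating, we obtain $\bar g\in\mathrm{GL}_\ell(\mathcal O(\mathbf D))$.

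Now suppose $e$ is constructed modulo $t^n$. It lifts modulo $t^{n+1}$, since $H^1(\mathbf D_\infty,L\otimes\widehat{\mathcal O})=0$. The matrix of the lift is $g_1+t^nu$, with $g_1$ over $A_{n+1}(\mathbf D)$ and $u$ over $\mathcal O(\mathbf D)_\perp$. Replacing $e$ by $e(1+t^nh)$ adds $\bar g\gamma(h)-h\bar g$ to $u$. On matrices over $\mathcal O(\mathbf D)_\perp$, this operator differs from $\gamma-1$ by an operator of norm at most $|p|^3$, so it is bijective. We can therefore arrange $u=0$. This proves the claim.

Put $\mathcal M_S=e\,A(S)^\ell$. Evaluating at the origin shows that $g(0)$ is conjugate to $g_0$ over $B_{\rm dR}^+$.

**Step 3: descending the lattice on annuli.** Let $S$ be an annulus. Consider sheaves $\mathcal F$ on $S_{\text{proét}}$ that are finite successive extensions of sheaves $G\otimes\widehat{\mathcal O}$, with $G$ an analytic vector bundle. They have no higher cohomology on $S_\infty$.

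The localization map
$$\mathcal F(S_\infty)\to\mathcal F(S_\infty)[(\gamma-1)^{-1}]$$
is surjective. For $G\otimes\widehat{\mathcal O}$ this follows from the decomposition of $\widehat{\mathcal O}(S_\infty)$, and in general it follows by induction. Let $\Phi(\mathcal F)$ be its kernel, the group of $\gamma$-unipotent sections. By the snake lemma, $\Phi$ is exact on short exact sequences of such sheaves. Also $\Phi(G\otimes\widehat{\mathcal O})=G(S)$, with trivial $\gamma$-action.

The sheaves $H_j$, $M/t^nM$ and $(M_0\cap t^jM)/t^nM$, for $0\le j\le q\le n$, are of this type. So $\Phi(H_j)$ is a filtration with graded pieces $E^j(S)$, and $\Phi(H_j)$ generates $H_j$ on $S_\infty$. This filtration is compatible with restriction to smaller annuli.

Since $\bar g$ is close to $1$, the operator $\gamma-1$ is bijective on $e\,\mathcal O(S)_\perp^\ell$. Hence $\Phi(M/tM)\subset e\,\mathcal O(S)^\ell$. Equality holds, because $\Phi(M/tM)$ generates $(M/tM)(S_\infty)$ and the projection to $\mathcal O(S)$ is $\mathcal O(S)$-linear. In particular $\bar g$ is unipotent. So $\gamma$ is unipotent on $\mathcal M_S/t^n$, and by dévissage
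$$\Phi(M/t^nM)=\mathcal M_S/t^n.$$

The series $\delta=\log\gamma$ therefore converges $t$-adically on $\mathcal M_{\mathbf D}$ and on $\mathcal M_S$. It satisfies
$$\delta(av)=t\partial(a)v+a\delta(v).$$
The characteristic polynomial of $g_0$ equals that of $\bar g(0)$, so $g_0$ is unipotent. Hence $g(0)$ is unipotent, and
$$\delta\text{ is nilpotent on }\mathcal M_{\mathbf D}/\tilde z\mathcal M_{\mathbf D}.\tag{4.1}$$

Let $\mathcal N_S\subset\mathcal M_S$ be the preimage of $\Phi(M_0/t^qM)$. For $n\ge q$, apply $\Phi$ to
$$0\to M_0/t^nM\xrightarrow{\ t\ }M_0/t^{n+1}M\to V\otimes\widehat{\mathcal O}\to0.$$
This gives $\mathcal N_S/t\mathcal N_S=V(S)$, on which $\gamma$ acts trivially. Thus
$$t^q\mathcal M_S\subset\mathcal N_S,\qquad\delta\mathcal N_S\subset t\mathcal N_S.\tag{4.2}$$
Exactness of $\Phi$ also gives, inside $t^j\mathcal M_S/t^{j+1}\mathcal M_S$,
$$t^j\Phi(H_j)=(\mathcal N_S\cap t^j\mathcal M_S)/(\mathcal N_S\cap t^{j+1}\mathcal M_S).\tag{4.3}$$

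**Step 4: a logarithmic connection on the whole disc.** We define free $\delta$-stable $A(\mathbf D)$-modules $\mathcal P_i$. Put $\mathcal P_0=\mathcal M_{\mathbf D}$ and
$$\mathcal P_{i+1}=\{v\in\mathcal P_i:\delta v\in t\mathcal P_i\}.$$
On $\mathcal P_i/t$ the operator $\delta$ is linear over the principal ideal domain $\mathcal O(\mathbf D)$, so its kernel is a direct summand. Hence $\mathcal P_{i+1}$ is obtained by multiplying part of a basis of $\mathcal P_i$ by $t$. It is free, and it is $\delta$-stable because $t\mathcal P_i\subset\mathcal P_{i+1}$.

Let $S$ be any annulus. The kernels above commute with the flat map $\mathcal O(\mathbf D)\to\mathcal O(S)$. By (4.2) and induction,
$$t^q\mathcal M_S\subset\mathcal N_S\subset\mathcal P_i\otimes A(S).$$
So the determinant of $\mathcal P_i\subset\mathcal P_0$ is a unit times $t^{d_i}$, with $d_i\le q\ell$. The sequence therefore stabilizes at a module $\mathcal P$ with $\delta\mathcal P\subset t\mathcal P$.

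Now $\nabla=\delta/t$ acts on $\mathcal P$ as $\partial+\Theta$, where $\Theta=\sum_{i\ge0}\Theta_i\tilde z^i$. It preserves every $\mathcal N_S$. Since $\mathcal P[1/t]=\mathcal M_{\mathbf D}[1/t]$, the residue $\Theta_0$ is nilpotent by (4.1).

**Step 5: the filtration extends.** Work modulo $t^q$. As in Fuchs's classical argument, solve $\partial G+\Theta G=G\Theta_0$ with $G=\sum G_i\tilde z^i$ and $G_0=1$. The recursion is
$$(i+\operatorname{ad}\Theta_0)G_i=-\sum_{l=1}^i\Theta_lG_{i-l}.$$
Since $\operatorname{ad}\Theta_0$ is nilpotent, $i+\operatorname{ad}\Theta_0$ has an inverse of norm $\ll|i|^{-2\ell}$. Hence $|G_i|\le c^i|i!|^{-2\ell}$ for some $c$, which grows at most geometrically. So $G$ and $G^{-1}$ converge on a smaller disc $\mathbf D'$. Over $\mathbf D'$, the module $\mathcal P/t^q$ has a basis in which $\nabla=\partial+\Theta_0$.

Let $S\subset\mathbf D'$ be an annulus. By Lemma 4.2, $\mathcal N_S/t^q(\mathcal P\otimes A(S))$ is generated by vectors that are constant in this basis. So $\mathcal N_S/t^q\mathcal M_S$ is generated by a submodule of $\mathcal M_{\mathbf D'}/t^q$.

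The map $A_q(\mathbf D')\to A_q(S)$ is flat, because both rings are $B_q$-flat and the map is flat modulo $t$. By (4.3), the filtration $\Phi(H_j)$ is therefore the restriction of a filtration of $e\,\mathcal O(\mathbf D')^\ell$. Saturate this filtration, so that it consists of direct summands. This does not change its restriction to $S$.

A direct summand is determined by its restriction to any one annulus. So the resulting filtration is independent of $S$, and it induces $H_j$ on all of $\mathbf D'\setminus\{0\}$.

Choose a basis $e'$ of $e\,\mathcal O(\mathbf D')^\ell$ adapted to the filtration. It induces frames of the $E^j$ on $\mathbf D'\setminus\{0\}$. It is also a basis of $L\otimes\widehat{\mathcal O}$ on the quasi-compact space $\mathbf D'_\infty$. So its maximum norm is uniformly equivalent to the norm defined by $L$. The same then holds on subquotients. ∎

## 5. Varieties with big Griffiths bundle

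The *Griffiths bundle* of a filtered bundle $V$ is $\Lambda=\bigotimes_j(\det\mathrm{gr}^jV)^{\otimes j}$.

**Theorem 5.1.** *Let $C$ be complete and algebraically closed of characteristic zero, and let $k\subset C$ be a subfield. Let $(Y,\Delta)$ be a smooth projective simple normal crossing pair over $k$. Let $V$ be an integrable log connection with nilpotent residues, filtered by subbundles. Assume one of the following:*

*(p) $k$ is a $p$-adic field and $V=D_{\rm dR,log}(L)$, where $L$ is de Rham with unipotent local monodromy;*

*(0) $k$ is trivially valued.*

*Let $f:\mathbf D_C^\times\to(Y\setminus\Delta)_C^{\rm an}$ be analytic. If $\Lambda$ is big on the Zariski closure of its image, taken in $Y$ or in $Y_C$, then $f$ is meromorphic.*

*Proof in case (p).* By Theorem 4.1, after a substitution $f^*\Lambda$ has a generator whose Hodge–Tate norm is bounded below. By Lemma 3.1, so is its model norm. Apply Lemma 2.2.

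*Proof in case (0).* Here $k\subset\mathcal O_C$ and the residue characteristic is zero. We use the norms given by the constant model $Y_{\mathcal O_C}$. The Plücker embeddings make $\Lambda$ a subbundle of a tensor construction $V'$ on $V$, which again has nilpotent residues.

Cover $Y$ by finitely many affine charts, each with a frame of $V'$ and with functions $x_i$ such that the $d\log x_i$ form a basis of $\Omega^1(\log\Delta)$. Write $\nabla$ for the pulled-back connection along $\partial$. Computing in a chart to which $f(\eta_r)$ specializes gives $\|\nabla v\|_r\le\|v\|_r$.

Let $e$ generate $f^*\Lambda$. Take $m$ maximal with
$$w=e\wedge\nabla e\wedge\dots\wedge\nabla^{m-1}e\ne0.$$
Then $\|w\|_r\le\|e\|_r^m$, and $w$ spans a $\nabla$-stable line. By Lemma 2.1, $w=hw_0$ with $h$ holomorphic and $w_0$ nowhere zero. We have $\nabla w_0=bw_0$, with $b$ holomorphic on $\mathbf D^\times$ and $|b|_r\le1$ for all $r$. Hence $b\in\mathcal O_C\langle z\rangle$.

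The function $\log\|w_0\|_r$ is continuous and piecewise affine in $\log r$, with integer slopes. We claim that it has only one slope.

Take $r<1$ outside a discrete set, and let $\mu$ be the slope there. One chart serves for all radii near $r$. The nonzero coordinates of $w_0$ and the functions $f^*x_i$ have no zeros or poles at those radii, and the dominant coordinates all have slope $\mu$. Let $\mu_i$ be the slope of $f^*x_i$. It vanishes unless $|f^*x_i|_r<1$. A function $g$ of slope $\lambda$, with no zeros or poles near radius $r$, satisfies $|\partial g/g-\lambda|_r<1$.

Divide $\nabla w_0=bw_0$ by a dominant coordinate and reduce to the residue field of $\eta_r$. We find that the reduction of $b(0)$ is an eigenvalue of $\mu+\sum\mu_iN_i$. Here the $N_i$ are the residues of $\bigwedge^mV'$ along the components of $\Delta$ through the specialization of $f(\eta_r)$. They commute and are nilpotent, so $\mu$ equals the reduction of $b(0)$. In residue characteristic zero this determines the integer $\mu$, proving the claim.

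Thus $\|e\|_r^m\ge|h|_r\|w_0\|_r\gg r^N$ for some $N$. Apply Lemma 2.2. ∎

## 6. Proof of Theorem A(i)

Enlarge $K$ to a complete algebraically closed field $C$. In residue characteristic $p$, put $\kappa=\overline{\mathbb Q}_p\subset C$. In residue characteristic zero, enlarge $C$ by Gauss extensions until it contains a trivially valued field $\kappa\cong\mathbb C$. In both cases identify $\kappa$ with $\mathbb C$, compatibly with the number field of definition in (a) and (b). Data of finite type over $\overline{\mathbb Q}_p$ descend to a finite extension of $\mathbb Q_p$.

We use two standard facts about polarized integral variations of Hodge structure. If the monodromy is trivial modulo $3$, the local monodromy is unipotent. When the local monodromy is unipotent, the Griffiths bundle of the canonical extension commutes with pullback, and it is big if the period map is generically immersive (Griffiths; see [BBT, §6]).

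**Case (a).** By (R2), assume the level is neat. Let $(Y,\Delta)$ be a smooth projective toroidal compactification with simple normal crossing boundary. The adjoint representation gives a filtered log connection $V$ with $\Lambda=\omega_Y(\Delta)^{\otimes2}$. Sections of a power of $\Lambda$ embed $X$ [Mu], so $\Lambda$ is big on every subvariety meeting $X$.

At every $p$-adic place, the adjoint local system is de Rham [LZ, Theorem 1.2] and has unipotent local monodromy. Its $D_{\rm dR,log}$ is $V$ [DLLZ, Theorem 5.3.1]. Apply Theorem 5.1.

**Case (c).** By (R1), assume $X/C$ is smooth, $f$ has Zariski dense image, and the period map is generically immersive. Spread out $X$ and its family over a finitely generated $\kappa$-subalgebra of $C$. We obtain a smooth $\kappa$-variety $U$ with a smooth projective family, and $X$ is a closed subvariety of $U_C$.

By (R2), assume the monodromy on $U$ is trivial modulo $3$. Compactify $U$ to a pair $(Y,\Delta)$. The Griffiths bundle of the family is big on the closure of $X$ in $Y_C$, by Griffiths' theorem and the Lefschetz principle. Apply (H3) and Theorem 5.1.

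**Case (b).** We use the following properties from [BOSY, §2.2]. The variety $X$ is quasi-projective over a number field. It carries a polarized integral variation $\mathbb V$ with quasi-finite period map. There is a proper surjection $P\to X$, with $P$ smooth and connected, such that over a dense open of $P$ the variation $\mathbb V$ is the cohomology of a smooth projective family.

Let $Z$ be a resolution of the Zariski closure of the image of $f$ in $X_\kappa$. By (R2), assume $\mathbb V_Z$ is trivial modulo $3$. Its Griffiths bundle on a normal crossing compactification is big. In residue characteristic zero, Theorem 5.1 finishes the proof.

In residue characteristic $p$ we must produce a de Rham local system on $Z$. Work over a sufficiently large finite extension $k$ of $\mathbb Q_p$. The $p$-adic cohomology of the family extends to a local system $L_P$ on $P$, because its geometric local monodromy is trivial. By (H3) and uniqueness of canonical extensions, $L_P$ is de Rham and $D_{\rm dR}(L_P)$ is the filtered connection of $\mathbb V_P$.

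Choose a smooth connected $W$ with a map to $Z\times_XP$ such that $W\to Z$ is dominant and generically finite. Replacing $Z$ by a finite étale cover, assume that $W\to Z$ is surjective on geometric fundamental groups. The kernel of $\pi_1(W)\to\pi_1(Z)$ lies in the geometric fundamental group, so it acts trivially on $L_W$. Thus $L_W$ descends to a local system $L_Z$, which is de Rham by (H3).

On a compactification of $W$, the Griffiths bundle of $L_Z$ pulls back to that of $\mathbb V_W$, which is big. So it is big itself, and Theorem 5.1 applies. ∎

## 7. Proof of Theorem B(i)

Let $k,Y,\Delta,L,E,\theta$ be as in §3. The local monodromy need not be unipotent. The next proposition replaces the curvature formula for kernels of Higgs fields.

**Proposition 7.1.** *Let $f:\mathbf D_k^\times\to Y^{\rm an}$ have image not contained in $\Delta$. Let $\sigma\ne0$ be a section of $f^*E^j$ killed by $f^*\theta:f^*E\to f^*E\otimes\Omega^1_{\mathbf D^\times}$ away from $f^{-1}\Delta$. Then there is an $N$ with $\|\sigma\|_r\gg r^N$ for all small $r\in|p|^{\mathbb Q}$.*

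*Proof.* The set $\Sigma=f^{-1}\Delta$ is discrete, though possibly infinite. On $S^\circ=\mathbf D^\times\setminus\Sigma$, the comparison (3.2) sends $\sigma$ to a section of $f^*L\otimes\mathcal O\mathbb C_{S^\circ}$ killed by the Higgs field. This is a section $\hat\sigma$ of $f^*L\otimes\widehat{\mathcal O}$ over $\widehat{\bar k}$, and it is nonzero wherever $\sigma$ is. Let $|\hat\sigma|$ be its norm with respect to the lattice $L$.

**Step 1: comparing norms.** Let $k'/k$ be finite and $z_0\in k'$, and put $w=z-z_0$. Let $\eta$ be the Gauss point of a circle $|w|=\rho$ contained in $\mathbf D^\times$, with $\rho\in|p|^{\mathbb Q}$. We claim that
$$|\hat\sigma|(\eta)\ll\|\sigma\|(\eta),\tag{7.1}$$
with a constant that depends on $k'$ but not on $\rho$.

Let $\Omega$ be a completed algebraic closure of the completed residue field of $\eta$. As in [YZ], use the canonical embedding $k'\subset B_{\rm dR}^+$ to define the lift
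$$\iota\Big(\sum b_iw^i\Big)=\sum b_i[w^\flat]^i\in B_{\rm dR}^+(\Omega)/t^2.$$
Extend it to quotients of Laurent series convergent on the circle. For $g\neq0$ define $\alpha(g)\in\Omega$ by
$$[g^\flat]=\iota(g)(1+t\alpha(g)).$$
Modulo $\mathbb Z_p$, this is independent of the choice of $g^\flat$, and $\alpha(gg')=\alpha(g)+\alpha(g')$.

Setting $w=[w^\flat]$ defines a projection from the fibre of $\mathcal O\mathbb C_{S^\circ}$ to $\Omega$ ([Sch, Proposition 6.10]; this is $\mathrm{pr}_\tau$ in [YZ]). It fixes $\hat\sigma$ and sends $y_i$ to $\alpha(f^*x_i)$. So, in a chart containing $f(\eta)$,
$$\hat\sigma(\eta)=\Pi\big(\alpha(f^*x_1),\dots,\alpha(f^*x_d)\big)\,\sigma(\eta).$$
It suffices to bound $\alpha$ independently of $g$ and $\rho$.

For an integer $c\ge1$, consider the $p$-adically complete subring
$$R_c=A_{\inf}(\Omega)/\xi^2+p^{-c}t\,\mathcal O_\Omega\subset B_{\rm dR}^+(\Omega)/t^2,$$
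where $\xi$ generates the kernel of $A_{\inf}(\Omega)\to\mathcal O_\Omega$. If $|g|\le1$ and $|\alpha(g)|\le|p|^{-c}$, then $\iota(g)\in R_c$. Conversely, if $|g|=1$ and $\iota(g)\in R_c$, then $|\alpha(g)|\le|p|^{-c}$.

The ring $\mathcal O_{k'}$ is finite over the Witt vectors of its residue field. So it lies in $R_c$ for some $c$ depending only on $k'$. Enlarge $c$ so that $|\alpha|\le|p|^{-c}$ on a uniformizer as well. By additivity, the same bound holds on every monomial $bw^i$.

A convergent Laurent series is a dominant monomial times a series $u$ with $|u|=1$ whose terms have absolute value at most $1$. Then $\iota(u)\in R_c$, so $|\alpha(u)|\le|p|^{-c}$. The bound follows for all series and their quotients, including the $f^*x_i$. This proves (7.1).

**Step 2: a maximum principle.** Work over $\widehat{\bar k}$. Let $S_0\subset S^\circ$ be a closed annulus minus finitely many open discs. Adjoining the $p$-power roots of $z$ and trivializing $L$ gives an affinoid perfectoid. Its ring is the completed union of the rings of finite étale covers of $S_0$. The Shilov boundary of each such cover lies over that of $S_0$. Hence the norm of a section of $f^*L^{\otimes n}\otimes\widehat{\mathcal O}$ on $S_0$ is bounded by its values on the Shilov boundary.

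Fix $r$ and $N$, and put $\tau=z^{-N}\hat\sigma$. Let $P$ be the monic polynomial whose roots are the finitely many points of $\Sigma$ in $r\le|z|\le1$. Remove from this annulus the open discs of radius $\rho$ around the roots, and apply the principle to $P\tau^{\otimes n}$. By (7.1), $|\tau|$ stays bounded on the new boundary points as $\rho\to0$, while $|P|$ tends to $0$ there. So every classical point $x\notin\Sigma$ of the annulus satisfies
$$|P(x)|\,|\tau|(x)^n\le\max\big(|\tau|(\eta_1),|\tau|(\eta_r)\big)^n.$$
Letting $n\to\infty$ gives $|\tau|(x)\le\max(|\tau|(\eta_1),|\tau|(\eta_r))$.

Choose $x$ with $|z(x)|<1$ and $\hat\sigma(x)\neq0$. Then choose $N$ so large that $|\tau|(x)>|\tau|(\eta_1)$. For all $r<|z(x)|$ we obtain $|\hat\sigma|(\eta_r)\ge|\tau|(x)\,r^N$. Now apply (7.1) with $z_0=0$. ∎

We use the Viehweg–Zuo construction in the following form [VZ; DLSZ, §§2.1–2.2].

> Let a smooth complex quasi-projective variety carry a maximally varying smooth projective family of polarized manifolds with semiample canonical bundle. After a proper birational modification, the base is $Y\setminus\Delta_0$, where $Y$ is smooth projective, $\Delta_0\subset\Delta$ are simple normal crossing divisors, and the following data exist:
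>
> - a smooth projective family over $Y\setminus\Delta$, whose $n$-th cohomology has Hodge bundle $(E,\theta)$ for the extension with residue eigenvalues in $[0,1)$;
> - a big line bundle $\Lambda$ on $Y$, and a nonzero map $\tau_0:\Lambda\to E^n$ whose iterates $\tau_j=\theta^j\tau_0$ take values in $E^{n-j}\otimes\operatorname{Sym}^j\Omega^1_Y(\log\Delta_0)$.

*Proof of Theorem B(i).* Enlarge $K$ to a $p$-adic field $k$. By (R1), assume that $X$ is smooth, $f$ has Zariski dense image, and the family has maximal variation.

The family is defined over a finitely generated field $k_0\subset k$. The Viehweg–Zuo data are defined over a finitely generated extension of $k_0$, which embeds in $\bar k$ over $k_0$ because $k$ is uncountable. So after a finite extension they are defined over $k$, and $f$ lifts to $Y\setminus\Delta_0$. By (H1) and (H3), $(E,\theta)$ comes from a de Rham local system as in §3.

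Since $f$ avoids $\Delta_0$, the vector field $v=df(\partial)$ is a holomorphic section of $f^*T_Y(-\log\Delta_0)$. From $|\partial g/g|_r\le1$ we get $\|v\|_r\ll1$. Let $e$ generate $f^*\Lambda$, and put
$$\sigma_j=\tau_j(e)(v,\dots,v).$$
These sections are holomorphic on all of $\mathbf D^\times$, and $\|\sigma_j\|_r\ll\|e\|_r$. We have $\sigma_0\ne0$ by Zariski density, and $\sigma_{n+1}=0$. The last nonzero $\sigma_j$ is killed by $f^*\theta$. Proposition 7.1 gives $\|e\|_r\gg r^N$, and Lemma 2.2 concludes. ∎

## 8. Higher-dimensional sources

**Proof of (ii) in Theorems A and B.** If $W$ is a smooth curve, then after a finite extension of $K$, part (i) extends $f$ to the compactifications, and GAGA applies. We reduce to this case with a generic line, following the method of Javanpeykar–Kucharczyk as adapted in [Su].

It suffices to show that the graph of $f$ is algebraic, so assume $W$ is integral of dimension $d$. Let $\Gamma\subset W\times X$ be the Zariski closure of the graph. It is irreducible. We claim that $\dim\Gamma=d$.

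After a finite extension, choose étale coordinates $x_1,\dots,x_d$ at a smooth rational point. Let $g\in K[[x]]$ be the expansion of an affine coordinate of $f$. Let $K'$ be the completion of $K(\lambda_1,\dots,\lambda_d)$ for the Gauss norm. It is discretely valued if $K$ is.

By the case of curves over $K'$, the series $g(\lambda s)$ is algebraic over $K'(s)$. By linear algebra, $P(\lambda,s,g(\lambda s))=0$ for some nonzero polynomial $P$ over $K$. Give each $\lambda_i$ weight $-1$ and $s$ weight $1$. Since $g(\lambda s)$ has weight $0$, we may take $P$ homogeneous. Then $P$ is a power of $s$ times a polynomial relation between $x=\lambda s$ and $g(x)$. This proves the claim.

So $\Gamma\to W$ is finite étale over a dense open. Over that open, $\Gamma^{\rm an}$ is connected and has a section, so it equals the graph. By density, $\Gamma^{\rm an}$ is the whole graph. ∎

**Proof of Theorem A(iii).** We use the following property over $\mathbb C$, due to Borel [Bo] in case (a) and to [BFMT] in case (b):

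> If $W$ is a smooth variety and $\Delta$ is a simple normal crossing divisor, then every morphism $W\setminus\Delta\to X$ extends to a morphism $W\to X^{\rm BB}$.

By the Lefschetz principle it holds over every algebraically closed field containing the field of definition.

Assume first that $K$ is algebraically closed. Embed $X^{\rm BB}$ in $\mathbb P^N$. By Lemma 2.1, $f=[g_0:\dots:g_N]$ for Laurent series without common zero. For $l\le a$, specialize all variables except $z_l$ to their Gauss point of radius $1$. This is injective on coefficients. Part (i), over the resulting larger field, shows that every $g_i$ has finite pole order in $z_l$.

After multiplying by a monomial, the $g_i$ thus lie in $T=K\langle z_1,\dots,z_{a+b}\rangle$. They define a morphism of schemes
$$\operatorname{Spec}T[1/z_1\cdots z_a]\to X,$$
because the source is reduced and Jacobson and its closed points map to $X$.

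The map $K[z]\to T$ is regular. By Popescu's theorem, $T$ is a filtered colimit of smooth $K[z]$-algebras $R$. So our morphism factors through some $\operatorname{Spec}R[1/z_1\cdots z_a]$. The divisor $z_1\cdots z_a=0$ has simple normal crossings in $\operatorname{Spec}R$. Hence we obtain $\operatorname{Spec}R\to X^{\rm BB}$, and the composite $\operatorname{Spec}T\to X^{\rm BB}$ gives the extension.

For general $K$, the extension over $\widehat{\overline K}$ is unique, hence Galois equivariant. The preimages of the standard affinoid charts of $\mathbb P^N$ are Galois-stable quasi-compact opens, so they are defined over $K$. The coordinate functions on them descend by the Ax–Sen–Tate theorem. ∎

## References

[BBT] B. Bakker, Y. Brunebarbe, J. Tsimerman, *o-minimal GAGA and a conjecture of Griffiths*, Invent. Math. 232 (2023).

[BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov*, preprint (2025).

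[BOSY] B. Bakker, A. Oswal, A. N. Shankar, Z. Yao, *p-adic hyperbolicity for Shimura varieties and period images*, arXiv:2509.25461.

[Bo] A. Borel, *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem*, J. Differential Geom. 6 (1972).

[CR] W. Cherry, M. Ru, *Rigid analytic Picard theorems*, Amer. J. Math. 126 (2004).

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[DLSZ] Y. Deng, S. Lu, R. Sun, K. Zuo, *Picard theorems for moduli spaces of polarized varieties*, arXiv:1911.02973.

[Fa] G. Faltings, *A p-adic Simpson correspondence*, Adv. Math. 198 (2005).

[Ha] D. Hansen, *Vanishing and comparison theorems in rigid analytic geometry*, Compos. Math. 156 (2020).

[JV] A. Javanpeykar, A. Vezzani, *Non-archimedean hyperbolicity and applications*, arXiv:1808.09880.

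[LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for p-adic local systems*, Invent. Math. 207 (2017).

[Lü] W. Lütkebohmert, *Riemann's existence problem for a p-adic field*, Invent. Math. 111 (1993).

[Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[OSZ] A. Oswal, A. N. Shankar, X. Zhu, with an appendix by A. Patel, *p-adic hyperbolicity for moduli spaces of abelian motives*, arXiv:2310.06104.

[vdP] M. van der Put, *Cohomology on affinoid spaces*, Compositio Math. 45 (1982).

[RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.

[Sch] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013); corrigendum, ibid. 4 (2016).

[Su] R. Sun, *Non-archimedean hyperbolicity of the moduli space of curves*, arXiv:2009.13096.

[VZ] E. Viehweg, K. Zuo, *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003).

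[YZ] J. Yang, K. Zuo, *A note on p-adic Simpson correspondence*, arXiv:2012.02058.
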